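\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\db}{\overline\partial}
\newcommand{\w}{\wedge}
\newcommand{\e}{\varepsilon}

\title{On the stability of locally conformally K\"ahler structures without the $\partial\overline\partial$-lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Goto proved that locally conformally K\"ahler (l.c.k) structures persist under deformations of the complex structure and of the flat line bundle $L$, assuming a twisted $\partial\db$-lemma and $H^3(X,L)=0$. We show that, when the Lee class is a real multiple of a rational class, the topological hypothesis alone makes every small deformation of $X$ an l.c.k manifold. No cohomological hypothesis is needed unless the monodromy of $L$ is one of finitely many algebraic numbers. The proof rests on a ``tamed implies K\"ahler'' theorem for twisted $(1,1)$-classes. It follows that, for such Lee classes, a manifold with an exact l.c.k structure has one with potential. We also show that the l.c.k and the taming Lee classes of a Kato surface coincide.
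\end{abstract}
\tableofcontents

\section{Introduction}
A Hermitian form $h$ on a compact connected complex manifold $X=(M,J)$ of dimension $n\ge2$ is an {\it l.c.k structure} if $dh=\eta\w h$ for a closed $1$-form $\eta$, the {\it Lee form}. We always assume $[\eta]\neq0$. Such a structure amounts to a K\"ahler form $\omega$ with values in a flat real line bundle $L$. It has {\it rank one} if $[\eta]$ is a real multiple of a rational class, which is automatic when $b_1(X)=1$.

The stability theorem of Kodaira and Spencer \cite{KS} does not extend to l.c.k structures: Belgun \cite{Bel} found l.c.k Inoue surfaces with arbitrarily small deformations that are not l.c.k. Ornea and Verbitsky \cite{OV1} proved stability for structures with potential. Goto \cite[Theorems 2.2, 2.3, 2.5]{Go} proved stability under deformations of $J$ when $(X,L)$ satisfies the $\partial\db$-lemma at degree $(0,2)$, and under deformations of $(J,L)$ when moreover $H^3(X,L)=0$. Apostolov and Dloussky \cite{AD2} applied this to surfaces with $b_1=1$.

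Recently Pan and Sheng \cite{PS} proved the $\partial\db$-lemma for the powers $L^a$, with $a$ outside a discrete set. That set can contain $a=1$ (Example \ref{ex}). Their result then does not allow one to apply Goto's criterion, since it provides no l.c.k structure for any other value of $a$.

We construct such structures, and so remove the $\partial\db$-lemma from the criterion. The following is a consequence of Lemma \ref{lem:o} and Theorem \ref{th:stab}.

\medskip
{\sc Main Theorem.} {\it Let $X$ carry an l.c.k structure of rank one with flat line bundle $L$. Assume that $H^3(X,L)=0$, or that $[\omega]=0$ in $H^2(X,L)$, or that the monodromy of $L$ is transcendental. Then, for every $a<1$ close to $1$, every complex structure sufficiently close to $J$ admits an l.c.k structure with flat line bundle $L^a$.}
\medskip

Thus, in rank one, either of Goto's two hypotheses suffices by itself for small deformations to be l.c.k. Every manifold satisfying both, in any rank, is also covered, because Goto's Theorem 2.3 moves its Lee class to a nearby rational class.

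The main step is Theorem \ref{th:pos}, an analogue of a consequence of the Demailly--P\u aun theorem \cite{DP}. It is not perturbative and holds in the whole range $0<a<1$. It has two further applications. Theorem \ref{th:exact} settles, in rank one, the problem of Ornea and Verbitsky \cite{OV2} of whether a manifold with an exact l.c.k structure has one with potential. Theorem \ref{th:kato} answers a question of Apostolov and Dloussky \cite{AD3} on Kato surfaces.

Our conclusion concerns existence. Unlike Goto's, the new structure need not be close to $h$, and outside the exact case its Lee class is moved slightly. We do not treat higher rank.

Section 2 contains the statements and Section 3 the proofs. Sections 4, 5 and 6 deal with exact structures, Kato surfaces and Inoue surfaces.

\section{Stability theorem for l.c.k structures of rank one}
Let $h$ be an l.c.k structure of rank one. There are a connected infinite cyclic covering $\pi:\tX\to X$, a generator $\gamma$ of its deck group, and a proper function $\tau$ on $\tX$ with
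$$\pi^*\eta=-d\tau,\qquad \tau\circ\gamma=\tau+\ell,\qquad \ell>0 .$$
We call $e^\ell$ the {\it monodromy}, and $\tau\to-\infty$, $\tau\to+\infty$ the {\it lower} and {\it upper ends}. Write $h_a=e^{a\tau}\pi^*h$ and $h=h_0$. The form $\omega=h_1$ is K\"ahler.

A form $u$ on $\tX$ has {\it weight} $\nu\in\C$ if $\gamma^*u=e^{\nu\ell}u$. These are the forms on $X$ with values in $L^\nu$, and $\cL^\nu$ denotes the associated holomorphic line bundle. K\"ahler forms of real weight $a$ correspond to l.c.k structures with Lee class $a[\eta]$. A real $2$-form is {\it taming} if its $(1,1)$-part is positive definite.

Fix a smooth nondecreasing function $\chi$ on $\R$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\begin{definition}
The {\it topological obstruction} of $h$ is the compactly supported class
$$o(h)=[\,d\chi(\tau)\w\omega\,]\in H^3_c(\tX,\R).$$
\end{definition}

If $o(h)=0$, we subtract a compactly supported form from $\chi(\tau)\omega$ and obtain a closed real $2$-form $\omega_+$ with
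\begin{equation}\label{eq:plus}
\omega_+=0\quad(\tau\ll0),\qquad \omega_+=\omega\quad(\tau\gg0).
\end{equation}

\begin{lemma}\label{lem:o}
We have $o(h)=0$ in each of the following cases:
\begin{enumerate}
\item[\rm(i)] $H^3(X,L)=0$;
\item[\rm(ii)] $[\omega]=0$ in $H^2(X,L)$;
\item[\rm(iii)] $e^\ell$ lies outside a finite set of algebraic numbers which depends only on the topology of the covering.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\gamma^*o(h)=e^\ell o(h)$. The module $H^3_c(\tX,\mathbb Q)\cong H_{2n-3}(\tX,\mathbb Q)$ is finitely generated over $\mathbb Q[\gamma^{\pm1}]$. Eigenvectors lie in the real span of its torsion submodule, which is finite dimensional. This gives (iii).

The map $u\mapsto\sum_k e^{-k\ell}\gamma^{k*}u$ sends compactly supported forms onto forms of weight $1$, and its kernel is the image of the injective map $\gamma^*-e^\ell$. In case (i) the long exact sequence (cf.\ \cite{Mil}) shows that $\gamma^*-e^\ell$ is surjective on the Noetherian module $H^3_c(\tX,\R)$. It is therefore injective.

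In case (ii), if $\omega=d\xi$, then $d\chi(\tau)\w\omega=-d(d\chi(\tau)\w\xi)$.
\end{proof}

\begin{theorem}\label{th:stab}
Let $h$ be an l.c.k structure of rank one on $X=(M,J)$ with $o(h)=0$. There is $a_0<1$ such that the following hold for each $a\in(a_0,1)$.
\begin{enumerate}
\item[\rm(i)] Every complex structure $J'$ sufficiently $C^\infty$-close to $J$ admits an l.c.k structure with flat line bundle $L^a$.
\item[\rm(ii)] If $H^3(X,L)=0$, then for every pair $(J',L')$ sufficiently close to $(J,L^a)$ there is an l.c.k structure on $(M,J')$ with flat line bundle $L'$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:pos}
Assume $o(h)=0$ and $0<a<1$. For a closed real $(1,1)$-form $\alpha$ of weight $a$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $\alpha+d\xi$ is taming for some real $1$-form $\xi$ of weight $a$;
\item[\rm(ii)] $\alpha+dd^c\Phi$ is K\"ahler for some smooth function $\Phi>0$ of weight $a$.
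\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:range}
Assume $o(h)=0$. We have $H^2(X,\cL^a)=0$ for all but finitely many $a\in(0,1)$. For such $a$, the class $a[\eta]$ is the Lee class of an l.c.k structure if and only if there is a closed taming form of weight $a$.
\end{corollary}

\section{Proof of the main theorems}
In this section $o(h)=0$ and $a\in(0,1)$ is fixed. Norms, distances and volumes refer to $h$, and charts are lifted from a finite atlas of $X$. We write $d^c=Jd$ on functions, with the sign for which $Q(\mu):=\mu\w J\mu\ge0$ for real $1$-forms $\mu$. The letter $C$ denotes constants that may change from line to line.

We first construct holomorphic sections on $\tX$ which decay at the lower end. We then find K\"ahler potentials for $\alpha$ of size $O(t)$ on the slabs $\{-t\le\tau\le0\}$. This linear bound allows us to pass from the slabs to $X$.

\subsection{Holomorphic sections on the covering}
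The use of the K\"ahler Laplacian in the next proof is due to Pan and Sheng \cite{PS}.

\begin{lemma}\label{lem:van}
There is a closed discrete set $Z\subset\C$ such that $H^q(X,\cL^\nu)=0$ for all $q$ and all $\nu\notin Z$.
\end{lemma}
\begin{proof}
By Gauduchon's theorem we may assume here, after a conformal change, that $dd^ch^{n-1}=0$. Stokes' formula gives
$$\int_Xdd^c\tau\w h^{n-1}=(n-1)\int_XQ(d\tau)\w h^{n-1}>0 .$$
Let $u\ne0$ be a holomorphic $q$-form of real weight $\nu$. Then $\log|u|^2-2\nu\tau$ is a function on $X$, and $dd^c\log|u|^2\ge-Ch$ with $C$ depending only on $h$. Integration against $h^{n-1}$ bounds $\nu$ from below. By the semicontinuity theorem the weights of nonzero holomorphic forms make up an analytic subset of $\C$, which is therefore discrete.

The Laplacian $\Delta$ of $\omega$ maps $(0,q)$-forms of weight $\nu$ to $(0,q)$-forms of weight $\nu-1$. This is a holomorphic family of elliptic operators of index zero on $X$. If $2\,{\rm Re}\,\nu=q+1-n$, then $|du|_\omega^2\,\omega^n$ and $|d^*u|^2_\omega\,\omega^n$ are $\gamma$-invariant, so we can integrate by parts on $X$. On this line $\Delta u=0$ implies $du=0$, so that $\bar u$ is holomorphic. Hence $\Delta$ is invertible for some $\nu$, and by the analytic Fredholm theorem for all $\nu$ outside a closed discrete set.

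Suppose $\Delta$ is invertible in weight $\nu+1$ for all $q$, and let $u$ be a $\db$-closed $(0,q)$-form of weight $\nu$. Write $u=\Delta v$. Then $\Delta\db v=0$, so $\db v=0$ and $u=2\db\,\db^*v$.
\end{proof}

Fix $w\in(a,1)$ which is not the real part of a point of $Z$, and put $\|u\|^2=\int_{\tX}|u|^2e^{-2w\tau}h^n$. Fourier series in the deck group decompose the corresponding $L^2$ Dolbeault complex into the complexes of $\cL^{w+iy}$, $0\le y\le2\pi/\ell$. These are acyclic, so
\begin{equation}\label{eq:gap}
\|u\|\le C(\|\db u\|+\|\db^*u\|)
\end{equation}
for $(0,q)$-forms on $\tX$, the adjoint now being taken for $\|\cdot\|$. This is the method of Taubes \cite{Tau}. It is used in \cite{OAI} to produce holomorphic sections on cyclic coverings of class VII surfaces.

Fix also $D_0$ with $e^{a(D_0-2\ell)}>3$.

\begin{lemma}\label{lem:sec}
There are a Hermitian holomorphic line bundle $E$ on $\tX$ and holomorphic sections $s=(s_1,\dots,s_r)$ such that:
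\begin{enumerate}
\item[\rm(i)] near the lower end $E$ has a unitary frame in which $\db_E=\db+\sigma$, where $\sigma$ and all its derivatives are $O(e^{w\tau})$;
\item[\rm(ii)] $|s|\le Ce^{w\tau}$ on $\{\tau\le0\}$;
\item[\rm(iii)] $s$ has no zero on $\{-D_0\le\tau\le3\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The closed form $F_0=\gamma^*\omega_+-e^\ell\omega_+$ has compact support, and
$$\omega_+=\sum_{k\ge0}e^{k\ell}(\gamma^{-k-1})^*F_0 .$$
Up to the differential of a compactly supported form, $F_0$ is a finite sum $\sum_m c_mF_m$. Here $c_m\in\R$, and $F_m$ is the Chern form of a unitary connection on a line bundle $E_m$, both being trivialized outside a compact set. Form the locally finite tensor product
$$E=\bigotimes_{k\ge0}\bigotimes_m\big((\gamma^{-k-1})^*E_m\big)^{\lfloor c_me^{k\ell}\rfloor}.$$
It has a unitary connection, trivial near the lower end, whose Chern form $F$ differs from $\omega_+$ by a form that is bounded with all its derivatives.

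The form $F^{0,2}$ is $\db$-closed, bounded with all its derivatives, and zero near the lower end. By (\ref{eq:gap}) and elliptic estimates, $F^{0,2}=\db\sigma_0$, where $\sigma_0$ and all its derivatives are $O(e^{w\tau})$. Change the connection so that its Chern form becomes $F'=F-d(\sigma_0+\bar\sigma_0)$. This has type $(1,1)$, so $E$ is holomorphic and (i) holds. Since $w<1$, the form $e^{-\tau}F'-h$ tends to zero with all derivatives at the upper end.

Estimate (\ref{eq:gap}) holds for $E$-valued $(0,1)$-forms supported near the lower end, by (i). It holds near the upper end by the Bochner--Kodaira--Nakano inequality \cite[Ch.~VII]{Dem}: the curvature of $E$ tends to $+\infty$, while the terms coming from torsion, the canonical bundle and the weight stay bounded. As $h$ is complete, $\db_E$ has closed range on $L^2$ sections \cite[Theorem 3.1.8]{MM}.

Let $x$ be a point with $\Lambda=e^{\tau(x)}$ large. On a ball of fixed radius centred at $x$ there is a holomorphic frame $e_x$ with
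$$e^{-C\Lambda|z|^2}\le|e_x|\le e^{-\Lambda|z|^2/C}.$$
Let $u$ be $e_x$ times a fixed cut-off function. Then $\|\db_Eu\|\le Ce^{-\Lambda/C}$, so $\db_Eu=\db_Ev$ with $\|v\|\le Ce^{-\Lambda/C}$. The mean value inequality on the ball of radius $\Lambda^{-1/2}$ gives $|v(x)|^2\le C\Lambda^{n+2w}\|v\|^2<1$. Thus $u-v$ is a holomorphic $L^2$ section which does not vanish at $x$. It satisfies (ii) by elliptic estimates.

Finitely many such sections have no common zero on a given compact slab near the upper end. Pulling back by a power of $\gamma$ gives (iii).
\end{proof}

Put $\psi=\chi(2-\tau)(\log|s|^2-C)$, with $C$ so large that $\psi\le0$. Then $\psi$ is smooth on $\{\tau\ge-D_0\}$, vanishes on $\{\tau\ge2\}$, tends to $-\infty$ at the lower end, and
\begin{equation}\label{eq:psi}
dd^c\psi\ge-Ch_w .
\end{equation}

\subsection{Monge--Amp\`ere measures}
Products of currents with continuous potentials are those of Bedford and Taylor \cite{BT}. We use the Chern--Levine--Nirenberg (CLN) inequalities and Richberg's approximation theorem as given in \cite[III.3 and I.5]{Dem}. A function $q$, smooth near $x$, {\it touches $u$ from below at $x$} if $q\le u$ near $x$ and $q(x)=u(x)$.

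\begin{lemma}\label{lem:visc}
There is a constant $C_n$ with the following property. Let $\kappa$ and $G>0$ be continuous real $(1,1)$-forms, and let $\phi$ be continuous with $\beta=\kappa+dd^c\phi\ge0$. Suppose that $\kappa+dd^cq>G$ fails at $x$ whenever $q$ touches $\phi$ from below at $x$. Then $\beta^n\le C_n\,\beta^{n-1}\w G$.
\end{lemma}
\begin{proof}
Let $0<\e<1$. Near a given point choose coordinates in which $\omega_0=dd^c|z|^2$ satisfies $G\le\omega_0\le2G$, and a constant form $\kappa_0$ with $\kappa\le\kappa_0\le\kappa+\e\omega_0$. Let $v$ be the sum of $\phi$ and a quadratic potential of $\kappa_0$. It is plurisubharmonic, and no $q$ with $dd^cq\ge2\omega_0$ touches it from below.

On a small ball $B_r=B(z_0,r)$ let $u\ge v$ be the continuous plurisubharmonic solution of $(dd^cu)^n=0$ with $u=v$ on $\partial B_r$. Then $u+2(|z-z_0|^2-r^2)\le v$. Otherwise a mollification of the left side, minus a constant, would touch $v$ from below. Hence $0\le u-v\le2r^2$.

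Take a cut-off function $\zeta$ in $B_r$, equal to $1$ on $B_{r/2}$, with $|dd^c\zeta|\le Cr^{-2}$. Then
\begin{align*}
\int_{B_{r/2}}(dd^cv)^n&\le\int(v-u)\,dd^c\zeta\w\sum_{k=0}^{n-1}(dd^cu)^k\w(dd^cv)^{n-1-k}\\
&\le C\int_{B_r}(dd^cv)^{n-1}\w\omega_0 .
\end{align*}
The last step uses the comparison principle: replacing $u$ by the smaller function $v$, which has the same boundary values, increases the total mass. Here $C$ depends only on $n$.

Averaging over $z_0$ and letting $r\to0$ gives $(dd^cv)^n\le4^nC(dd^cv)^{n-1}\w\omega_0$. Therefore $\beta^n\le C_n(\beta+2\e G)^{n-1}\w G$ everywhere. Let $\e\to0$.
\end{proof}

\begin{lemma}\label{lem:cap}
Let $p>0$ and $0<\delta<1/4$. Let $u$ be continuous on the unit ball $U\subset\C^n$, with $dd^cu\ge dd^c|z|^2$, and with $u\le K$ for $|z|\le\delta$. Then
$$\int_Ue^{-pu}(dd^cu)^n\ge C^{-1}e^{-pK}|\log\delta|^{-n},\qquad C=C(n,p).$$
\end{lemma}
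\begin{proof}
By mollification we may assume $u$ smooth. For a cut-off function $\zeta$, completing the square gives
$$dd^c(\zeta^2e^{-pu})\ge e^{-pu}\big(dd^c\zeta^2-4Q(d\zeta)-p\zeta^2dd^cu\big)\ge-Ce^{-pu}dd^cu .$$
Put $v=\max(\log|z|/|\log\delta|,-1)$, so that $-1\le v\le0$. For a closed positive current $S$ of bidimension $(1,1)$ we get
$$\int\zeta^2e^{-pu}dd^cv\w S=\int v\,dd^c(\zeta^2e^{-pu})\w S\le C\int_{{\rm supp}\,\zeta}e^{-pu}dd^cu\w S .$$
Applying this $n$ times on increasing balls gives
$$\int_{|z|<1/2}e^{-pu}(dd^cv)^n\le C\int_Ue^{-pu}(dd^cu)^n.$$
The measure $(dd^cv)^n$ is carried by $\{|z|=\delta\}$, and its mass is a fixed multiple of $|\log\delta|^{-n}$.
\end{proof}

The next lemma shows that no mass is lost at the lower end. Let $\Gamma$ be smooth, convex and nondecreasing, with $\Gamma=0$ on $(-\infty,-2]$ and $\Gamma(0)=1$. The function $\zeta_\e=\Gamma(\e\psi)$ is smooth, vanishes near the lower end, and equals $1$ on $\{\tau\ge2\}$.

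\begin{lemma}\label{lem:cut}
Let $b,N>0$. Consider the continuous functions $\phi$ on $\{\tau<4\}$ with $|\phi|\le N$ and $\hat\beta:=dd^c\phi+Nh_b\ge0$. As $\e\to0$, the integrals
$$\int e^{b\tau}(1-\zeta_\e^2)\,\hat\beta^k\w h^{n-k}\quad(0\le k\le n),\qquad\int Q(d\zeta_\e)\w\hat\beta^{n-1}$$
tend to zero uniformly in $\phi$.
\end{lemma}
\begin{proof}
By CLN the mass of $\hat\beta^k\w h^{n-k}$ on unit slabs in $\{\tau\le3\}$ is uniformly bounded. On each fixed slab the integral of $|\psi|$ against this measure is also bounded uniformly in $\phi$. Since $0\le1-\zeta_\e^2\le\min(1,C\e|\psi|)$, summing over the slabs proves the first assertion.

By (\ref{eq:psi}) we have $2Q(d\zeta_\e)\le dd^c\zeta_\e^2+C\e h_w$, and the last term contributes $O(\e)$ on $\{\tau\le2\}$. Since $d\hat\beta=N\,dh_b$, the currents $d\hat\beta^{n-1}$ and $dd^c\hat\beta^{n-1}$ are dominated there by $Ce^{b\tau}\sum_k\hat\beta^k\w h^{n-k}$. Integrate by parts with the compactly supported function $\zeta_\e^2-\chi(\tau+m)$, and let $m\to\infty$. This gives
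$$\int dd^c\zeta_\e^2\w\hat\beta^{n-1}=\int(\zeta_\e^2-1)\,dd^c\hat\beta^{n-1},$$
which tends to zero by the first assertion.
\end{proof}

\subsection{Potentials on long slabs}
\begin{proposition}\label{prop:slab}
Let $\alpha$ and $\xi$ be as in Theorem \ref{th:pos}\,{\rm(i)}. There are $c_1,C_1>0$ such that, for every $t\ge1$, some smooth function $u_t$ near $\{-t\le\tau\le0\}$ satisfies
$$0\le u_t\le C_1t,\qquad\alpha+dd^cu_t\ge c_1h_a .$$
\end{proposition}

As in \cite{DP}, the proof concentrates Monge--Amp\`ere mass. A degenerate equation whose background form depends on the unknown is also used in \cite{PSY}. The logarithmic kernel in Step 2 is suggested by the regularization of Kiselman and Demailly \cite{Dem2}.

\begin{proof}
Put $\alpha'=\alpha+\omega$ and $G=h_a+\omega$. Since $a<1$, the form $\omega$ dominates $h_a$ at the upper end. Cutting off $\xi$ far up, we obtain a form $\xi'$, zero near the upper end, and $\lambda>0$ with
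$$(\alpha'+d\xi')^{1,1}\ge\lambda G .$$
We have $Q(\xi')\le Ce^{2a\tau}h$, and $e^{2a\tau}y^a=e^{a\tau}(ye^\tau)^a\le e^{a\tau}(1+ye^\tau)$ for $y>0$. As $\tau$ is bounded above on the support of $\xi'$, there is $K$ such that
\begin{equation}\label{eq:xi}
(1+y^a)\,Q(\xi')\le K(\lambda G+y\omega)\qquad\text{for all }y>0 .
\end{equation}
We fix
$$p=\frac a{3nK},\qquad g(y)=(py)^{-1/a},\qquad c=\frac\lambda{12C_n},\qquad b=\frac a{1+a}.$$

{\it Step 1: an integral inequality.}
Let $\phi>0$ be continuous, put $\vartheta=g(\phi)\omega$, and assume
\begin{equation}\label{eq:sub}
\beta:=\alpha'+g(\phi)\,\omega+dd^c\phi\ge0 .
\end{equation}
Let $\zeta$ be smooth with compact support. For $0\le k<n$ put $S_k=e^{-p\phi}\beta^k\w\vartheta^{n-1-k}$ and
$$I_k=\int\zeta^2S_k\w(\lambda G+\vartheta),\qquad M_k=\int\zeta^2S_k\w\beta,\qquad\mathcal R=\sum_k\int Q(d\zeta)\w S_k .$$
Terms of index $-1$ are zero. We claim that
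\begin{equation}\label{eq:main}
M_{k-1}\le I_k\le2M_k+C\mathcal R,\qquad C=C(n,p).
\end{equation}
The first inequality holds because $S_{k-1}\w\beta=S_k\w\vartheta$ for $k\geq1$. For the second we may assume $\phi$ smooth. Indeed, Richberg's theorem approximates $\phi$ uniformly by smooth functions which satisfy (\ref{eq:sub}) near ${\rm supp}\,\zeta$ with $\alpha'+\e\omega$ in place of $\alpha'$, and all the integrals converge.

We have $d\beta=d\vartheta=-\frac pa\,g(\phi)^a\,d\phi\w\vartheta$. Hence $dS_k=-d\phi\w P_k$, where
$$P_k=pS_k+\frac pa\,g(\phi)^a\big(kS_{k-1}+(n-1-k)S_k\big)\ \ge\ pS_k .$$
Put $\mu=d^c\phi-\xi'$, so that $d\mu=\beta-\vartheta-(\alpha'+d\xi')$. By Stokes' formula,
$$M_k-I_k\ge\int\zeta^2S_k\w d\mu=\int\zeta^2d\phi\w\mu\w P_k-2\int\zeta\,d\zeta\w\mu\w S_k .$$
Pointwise we have
\begin{align*}
d\phi\w\mu\w P_k&\ge\tfrac12\big(Q(\mu)-Q(\xi')\big)\w P_k,\\
2\zeta\,d\zeta\w\mu\w S_k&\le\big(\tfrac p2\zeta^2Q(\mu)+\tfrac2pQ(d\zeta)\big)\w S_k .
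\end{align*}
The terms in $Q(\mu)$ add up to a nonnegative quantity. By (\ref{eq:xi}) and the choice of $p$,
$$M_k\ge I_k-\tfrac16(I_k+I_{k-1})-\tfrac2p\mathcal R .$$
By induction $I_{k-1}\le2M_{k-1}+C\mathcal R\le2I_k+C\mathcal R$, and (\ref{eq:main}) follows.

\medskip
{\it Step 2: a supersolution.}
Let $t,B\ge1$. Suppose that no continuous $u$ with $0\le u\le B$ satisfies
\begin{equation}\label{eq:goal}
\alpha'+dd^cu\ge cG
\end{equation}
near $W=\{-t\le\tau\le0\}$. We shall prove that $B\le Ct$. From now on constants are independent of $t$ and $B$.

Let $\Psi$ be the supremum of all continuous $u:\tX\to[0,B]$ which satisfy (\ref{eq:goal}) on $\{u>0\}\cap\{-t-1<\tau<1\}$. This family is closed under finite maxima. The function $\Psi$ is lower semicontinuous and equals $B$ outside $\{-t-1\le\tau\le1\}$. By our assumption and the compactness of $W$, we have $\Psi(x_0)=0$ for some $x_0\in W$.

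If $q$ touches $\Psi$ from below at a point $y$ with $\Psi(y)<B$, then $\alpha'+dd^cq>cG$ fails at $y$. Otherwise make the contact strict. For small $\e>0$, some member $u$ of the family then exceeds $q+\e$ on a small sphere around $y$. Replacing $u$ by $\max(u,q+\e)$ inside the sphere contradicts the definition of $\Psi(y)$.

Put $k_\delta(x,y)=\log(1+d(x,y)^2/\delta^2)$. In a chart, for small $v$, the function $d(z+v,z)^2$ is smooth and comparable with $|v|^2$, and its $z$-derivatives are $O(|v|^2)$. Thus
\begin{equation}\label{eq:kernel}
|dd^c_z\,k_\delta(z+v,z)|\le C\qquad\text{uniformly in $\delta$ and $v$.}
\end{equation}
Choose small constants $r_0,c_0>0$, put $A=c_0e^{-t}$, and define $\delta$ by $A\log(1+r_0^2/\delta^2)=B$. Then $|\log\delta|\le CBe^t$. The function
$$\Psi_\delta(x)=\min_y\{\Psi(y)+Ak_\delta(x,y)\}$$
is Lipschitz and takes values in $[0,B]$. It equals $B$ outside $\{-t-2\le\tau\le2\}$, and $\Psi_\delta\le1$ on the ball of radius $\delta$ around $x_0$.

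Suppose $q$ touches $\Psi_\delta$ from below at $x$, and $\Psi_\delta(x)<B$. A minimizing $y$ has $d(x,y)<r_0$ and $\Psi(y)<B$. With $v=x-y$, the function $z\mapsto q(z+v)-Ak_\delta(z+v,z)$ touches $\Psi$ from below at $y$. Moving from $y$ to $x$ changes $\alpha'$ and $G$ by at most $Cr_0G$, and $Ah\le Cc_0G$ at $y$. By (\ref{eq:kernel}), if $r_0$ and $c_0$ are small enough,
\begin{equation}\label{eq:super}
\alpha'+dd^cq>2cG\quad\text{fails at }x .
\end{equation}

{\it Step 3: an envelope.}
Define $K_0$ by $g(K_0)=c$, and put $\phi_0=\e_0(1+e^{-\tau})^{-b}$. The form $g(\phi_0)\omega$ is comparable with $\e_0^{-1/a}(h_b+\omega)$, and $b<a$. So $\phi_0$ satisfies (\ref{eq:sub}) for a small fixed $\e_0<K_0$.

Given $D>t+3$, choose a Lipschitz function $O$ with $\phi_0\le O\le K_0+\Psi_\delta$ and
$$O=K_0+\Psi_\delta\ \text{ on }\{\tau\ge-D\},\qquad O=\phi_0\ \text{ on }\{\tau\le-D-1\}.$$
Let $\phi$ be the supremum of the viscosity subsolutions of (\ref{eq:sub}) lying between $\phi_0$ and $O$. It is an upper semicontinuous subsolution \cite[\S4]{CIL}.

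To see that $\phi$ is continuous, let $\e>0$ and consider the continuous function
$$u(x)=\max_y\{\phi(y)-A'k_{\delta'}(x,y)\}-\e\ \ge\ \phi(x)-\e .$$
Take first $A'$ and then $\delta'$ small. The maximizing $y$ is then uniformly close to $x$, so $u\le O$. At a point with $\tau(x)>-D-2$ and $u(x)\ge\phi_0(x)$, translate test functions as in Step 2. The resulting error is at most $C_D(A'+d(x,y))\omega$, where $C_D$ depends on $D$. It is absorbed by
$$g(u(x))-g(\phi(y))\ge\e\,|g'(K_0+B)|.$$
Thus $\max(u,\phi_0)$ is a subsolution, and $\phi-\e\le u\le\phi$. So $\phi$ is continuous, and it satisfies (\ref{eq:sub}) in the sense of currents.

We record three properties, all with constants independent of $D$.
\begin{enumerate}
\item[(a)] We have $0<\phi\le K_0+B$ and $C^{-1}B^{-1/a}\omega\le\vartheta\le C(h_b+\omega)$.
\item[(b)] We have $\phi=K_0+B$ on $\{\tau\ge R\}$, where $R=\log B+C\ge5$. Indeed $\alpha'\ge\omega/2$ near the upper end, so $\max\{\phi_0,(K_0+B)\chi(\tau-R+1)\}$ is a subsolution below $O$.
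\item[(c)] On $\{\tau>-D\}$ we have $\beta^n\le C\beta^{n-1}\w G$. On its open subset $\{\phi<K_0+B\}$ we have $\beta^n\le\frac\lambda4\beta^{n-1}\w G$.
\end{enumerate}
To prove (c), let $q$ touch $\phi$ from below at $x$, and put $\beta_q=\alpha'+\vartheta+dd^cq$ at $x$. If $\phi(x)<O(x)$, then $\beta_q>0$ fails, since otherwise $\phi$ could be increased near $x$. If $\phi(x)=O(x)<K_0+B$, then $\vartheta\le cG$ at $x$, so $\beta_q>3cG$ fails by (\ref{eq:super}). If $\phi(x)=K_0+B$, then $q$ has a local maximum at $x$ and $\beta_q\le CG$. Now apply Lemma \ref{lem:visc}.

\medskip
{\it Step 4: comparison of masses.}
Let $U$ be a small coordinate ball of fixed size centred at $x_0$, identified with the unit ball. By (a), a function $\tilde\phi=\phi+C|z|^2$ satisfies
\begin{equation}\label{eq:local}
dd^c|z|^2\le dd^c\tilde\phi\le Ce^tB^{1/a}(\beta+\vartheta)\qquad\text{on }U.
\end{equation}
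Take $\zeta=\zeta_\e\,\chi(R+1-\tau)$. By (a), Lemma \ref{lem:cut} applies to $\phi$ with a constant $N$ independent of $D$, and we may take $N$ so large that $\beta+\vartheta\le\hat\beta$ on $\{\tau<4\}$. We can therefore choose $\e$, independently of $D$, such that
$$\sum_k\int Q(d\zeta_\e)\w S_k\le e^{-pB},\qquad\int_U(1-\zeta^2)(dd^c\tilde\phi)^n\le e^{-pB}.$$
Then we choose $D$ with ${\rm supp}\,\zeta\subset\{\tau>-D\}$.

By (a) and CLN, the mass of $(\beta+\vartheta)^{n-1}\w h$ on each unit slab in $\{\tau\le R+1\}$ is at most $CB^{n-1}$. Hence $\int\zeta^2\beta^{n-1}\w G\le CB^n$, and (b) gives $\mathcal R\le CB^ne^{-pB}$. By (c),
$$M_{n-1}\le\tfrac14I_{n-1}+CB^ne^{-pB}.$$
Together with (\ref{eq:main}) this bounds $I_{n-1}$ by $CB^ne^{-pB}$, and then likewise all $I_k$ and $M_k$. Thus
$$\int\zeta^2e^{-p\phi}(\beta+\vartheta)^n\le CB^ne^{-pB}.$$
On the other hand $\phi\le K_0+1$ on the ball of radius $\delta$ around $x_0$. Lemma \ref{lem:cap} and (\ref{eq:local}) give
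$$C^{-1}(Be^t)^{-n}\le\int_Ue^{-p\tilde\phi}(dd^c\tilde\phi)^n\le Ce^{nt}B^{n+n/a}e^{-pB}.$$
It follows that $B\le Ct$.

So for every $t\ge1$, inequality (\ref{eq:goal}) has a continuous solution near $W$ with $0\le u\le Ct$. Fix an integer $m>0$ such that $\omega\le\frac c2h_a$ near $\{\tau\le-m\ell\}$. There $\alpha+dd^cu\ge\frac c2h_a$. Replace $t$ by $t+m\ell$ and $u$ by $e^{am\ell}u\circ\gamma^{-m}$. Richberg's theorem then gives $u_t$.
\end{proof}

\subsection{From slabs to the compact manifold}
{\sc Proof of Theorem \ref{th:pos}.}
Clearly (ii) implies (i). Assume (i). We use the duality of Harvey and Lawson \cite{HL}, introduced into l.c.k geometry by Otiman \cite{Ot}. A current of weight $-a$ pairs over $X$ with forms of weight $a$. By the Hahn--Banach theorem, the convex set $\{\alpha+dd^c\Phi:\Phi\ge0\}$ meets the open cone of positive forms provided that the following holds.

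\medskip
$(*)$\quad{\it If $T\neq0$ is a positive current of bidimension $(1,1)$ and weight $-a$ with $dd^cT\le0$, then $\langle T,\alpha\rangle>0$.}
\medskip

\noindent
Adding a small multiple of $e^{a\tau}$ then makes $\Phi$ positive.

We prove $(*)$ for currents supported in $\tY=\pi^{-1}(Y)$, by Noetherian induction on the closed analytic subset $Y\subset X$. So let $Y\ne\emptyset$, and assume $(*)$ for all proper closed analytic subsets of $Y$. With $s$ as in Lemma \ref{lem:sec}, put
$$m_j=\max\{|s(x)|:x\in\tY,\ \tau(x)\le-j\ell\}\le Ce^{-wj\ell}\qquad(j\ge0).$$

{\it Case 1: $\liminf j^{-1}\log m_j=-\infty$.}
By (\ref{eq:psi}) we can fix $\e>0$ with $\e\,dd^c\psi\ge-\frac12c_1h_a$ on $\{\tau\le0\}$. For a suitable large $t=(j+1)\ell$, the function $v=u_t+\e\psi+2C_1t$ on $\{-t\le\tau\le0\}$ satisfies $\alpha+dd^cv\ge\frac12c_1h_a$ and
$$v\le3C_1t,\qquad v\ge C_1t\ \text{ on }\{\tau\ge-D_0\},\qquad v<0\ \text{ on }\tY\cap\{\tau\le-t+\ell\}.$$
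Define a function of weight $a$ by
$$\Phi(x)=\max\{e^{-ak\ell}v(\gamma^kx):-t\le\tau(\gamma^kx)\le0\}.$$
Each orbit meets $\{-D_0\le\tau\le-D_0+\ell\}$, so $e^{-a\tau}\Phi\ge e^{a(D_0-\ell)}C_1t>3e^{a\ell}C_1t$. Hence, for $x$ near $\tY$, the maximum is not attained with $\gamma^kx$ near either boundary of the slab. So near $\tY$ the function $\Phi$ is continuous and positive, and $\alpha+dd^c\Phi\ge\frac12c_1h_a$.

Richberg's construction, carried out one ball at a time in flat trivializations of $L^a$, makes $\Phi$ smooth near $\tY$ and keeps both $\Phi$ and $\alpha+dd^c\Phi$ positive. After cutting off $\Phi$ away from $Y$ we get
$$\langle T,\alpha\rangle\ge\langle T,\alpha+dd^c\Phi\rangle>0 .$$

{\it Case 2: $m_j\ge e^{-Nj}$ for some $N\ge w\ell$ and all large $j$.}
We first produce a holomorphic function on $\tY$. Since $e^{2Nj}m_j\to\infty$, there are arbitrarily large $j_0$ at which this sequence exceeds all its earlier terms. Given such a $j_0$, let $j$ maximize $e^{wj\ell/2}m_j$ over $j\ge j_0$. Then
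$$m_{j+k}\le e^{-wk\ell/2}m_j\quad(k\ge0),\qquad m_{j-k}\le e^{2Nk}m_j\quad(0\le k\le j).$$
Write $s$ in the frame of Lemma \ref{lem:sec}\,(i). Along these $j$ the maps $m_j^{-1}s\circ\gamma^{-j}$ are locally uniformly bounded on $\tY$, and each has norm $1$ at some point of $\tY\cap\{-\ell\le\tau\le0\}$.

The $\db$-closed forms $(\gamma^{-j})^*\sigma$ tend to zero, so on any ball these maps become holomorphic after multiplication by functions tending to $1$. By Montel's theorem on the reduced space $\tY$, a subsequence converges. A component of the limit is a holomorphic function $f\not\equiv0$ on $\tY$ such that
\begin{equation}\label{eq:f}
f\to0\ \text{ at the lower end},\qquad\log|f|\le C(1+\tau)\ \text{ for }\tau\ge0 .
\end{equation}

If a local holomorphic function $F$ vanishes on $\tY$, testing $dd^cT$ on a cut-off of $|F|^2$ gives $dd^c|F|^2\w T=0$, hence $dF\w T=0$. Extend $f$ smoothly to $\tX$ by patching local holomorphic extensions with a partition of unity. When $d$, $d^c$ or $dd^c$ of a function of $f$ is multiplied by $T$, we may then compute as if $f$ were holomorphic on $\tX$.

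Let $\rho$ be a smooth convex function of $\log|f|$, of linear growth, which vanishes exactly when $|f|\le\e$. With $\zeta=\chi(R+1-\tau)$ we have, after multiplication by $T$,
$$dd^c(\zeta^2\rho^2)\ge\zeta^2Q(d\rho)-C\rho^2\,1_{\{R\le\tau\le R+1\}}\,h .$$
By (\ref{eq:f}), $\zeta\rho$ has compact support on $\tY$. The mass of $T$ on $\{R\le\tau\le R+1\}$ is $O(e^{-aR})$. Therefore
$$\int\zeta^2Q(d\rho)\w T+\int\zeta^2\rho^2(-dd^cT)\le CR^2e^{-aR}.$$
Letting $R\to\infty$ and then $\e\to0$, we find that
\begin{equation}\label{eq:null}
df\w T=0\quad\text{and}\quad dd^cT=0\qquad\text{on }\{f\ne0\}.
\end{equation}
The same holds for each $f_k=f\circ\gamma^k$. The common zero set of the $f_k$ in $\tY$ is $\tY_1=\pi^{-1}(Y_1)$ for a proper closed analytic subset $Y_1\subset Y$. Put
$$V_\e=\{x\in\tY:|f_0(x)|>\e,\ |f_k(x)|\le\e\text{ for all }k<0\},\qquad T_\e=1_{V_\e}T .$$
The function $1_{V_\e}$ is obtained by bounded pointwise limits from finite products of smooth functions of the $f_k$. Each factor can be taken constant near $f_k=0$, and the factor in $f_0$ zero there. So (\ref{eq:null}) gives $dd^cT_\e=0$.

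By (\ref{eq:f}), $\tau$ is bounded below on $V_\e$. The translates of $V_\e$ are disjoint, and their union is $\tY\cap\{\sup_k|f_k|>\e\}$. In particular the measure $\mu_\e=T_\e\w h_a$ has finite total mass on $\tX$.

Let $R=m\ell$ be large and put $t=R+C$, with $C$ such that $\tau>-C+1$ on $V_\e$. The function $e^{aR}u_t\circ\gamma^{-m}$ is bounded by $CRe^{aR}$. Take its regularized maximum with a function of $\tau$ that rises from $-C'Re^{aR}$ to $C'Re^{aR}$ inside $\{R-\ell<\tau<R\}$, where $C'$ is large. We obtain a smooth function $u$ near ${\rm supp}\,T_\e$, constant on $\{\tau\ge R\}$, with
$$\alpha+dd^cu\ge c_1h_a\quad(\tau\le R-\ell),\qquad\alpha+dd^cu\ge-CR\,h_a\quad(R-\ell\le\tau\le R).$$
Since $\int T_\e\w dd^cu=0$,
$$\int T_\e\w\alpha\ge c_1\mu_\e\{\tau\le R-\ell\}-CR\,\mu_\e\{R-\ell<\tau\le R\}-C\mu_\e\{\tau>R\}.$$
The measure $\mu_\e$ is finite and $\sum1/m$ diverges, so the middle term tends to zero along a subsequence. Hence $\int T_\e\w\alpha\ge c_1\int T_\e\w h_a$.

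Taking all translates of $V_\e$ and letting $\e\to0$, we see that $T'=1_{\tY\setminus\tY_1}T$ satisfies $dd^cT'=0$ and $\langle T',\alpha\rangle\ge c_1\langle T',h_a\rangle$. The induction hypothesis applies to $T-T'$, which is supported in $\tY_1$. At least one of these two currents is nonzero, so $\langle T,\alpha\rangle>0$. \qed

\medskip
{\sc Proof of Corollary \ref{cor:range}.}
The first assertion follows from Lemma \ref{lem:van}. Let $\Omega$ be a closed taming form of weight $a$. If $H^2(X,\cL^a)=0$, then $\Omega^{0,2}=\db\sigma$ with $\sigma$ of weight $a$. Apply Theorem \ref{th:pos} to $\alpha=\Omega-d(\sigma+\bar\sigma)$. The converse is clear. \qed

\medskip
{\sc Proof of Theorem \ref{th:stab}.}
For $a<1$ put
\begin{equation}\label{eq:Omega}
\Omega_a=\sum_{k\in\mathbb Z}e^{-ak\ell}\,\gamma^{k*}(\omega-\omega_+).
\end{equation}
On $\{0\le\tau\le\ell\}$, by (\ref{eq:plus}), the terms vanish for $k\gg0$ and equal $e^{(1-a)k\ell}\omega$ for $k\ll0$. So $\Omega_a$ is a closed form of weight $a$, and $(1-a)\ell\,\Omega_a\to\omega$ on this slab as $a\to1$. For $a$ close to $1$ it is taming, and $H^2(X,\cL^a)=0$. Corollary \ref{cor:range} gives a K\"ahler form $\omega_a$ of weight $a$.

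It remains to perturb $\omega_a$, which is the situation of \cite{Go} with vanishing cohomology groups. The Dolbeault Laplacian on $(0,2)$-forms is invertible for $(J,L^a)$. It stays so, with uniform estimates, for nearby pairs $(J',L')$. Let $\omega'$ be a closed $L'$-valued real $2$-form close to $\omega_a$. Its $(0,2)$-part for $J'$ is small and $\db$-closed, hence equal to $\db\sigma$ with $\sigma$ small in $C^1$. Then $\omega'-d(\sigma+\bar\sigma)$ is an $L'$-valued K\"ahler form on $(M,J')$.

For (i) take $\omega'=\omega_a$. In case (ii) we have $H^3(X,L^a)=0$ for $a$ close to $1$. Identify $L'$ with $L^a$ as a smooth bundle. By the same argument the small closed form $d_{L'}\omega_a$ equals $d_{L'}\kappa$ with $\kappa$ small, and we take $\omega'=\omega_a-\kappa$. \qed

\section{Exact l.c.k structures}
An l.c.k structure is {\it exact} if $[\omega]=0$ in $H^2(X,L)$. It {\it has a potential} if $\omega=dd^c\Phi$ for a positive $L$-valued function $\Phi$. Goto \cite[\S\S4, 5]{Go} showed that an exact structure need not have a potential. In rank one, however, the manifold always carries another structure that does.

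\begin{theorem}\label{th:exact}
If $X$ has an exact l.c.k structure of rank one, then it has an l.c.k structure with potential and with the same flat line bundle $L$. Consequently every pair $(J',L')$ sufficiently close to $(J,L)$ admits an l.c.k structure.
\end{theorem}
\begin{proof}
Let $\omega=d\xi$ with $\xi$ of weight $1$, and take $\omega_+=d(\chi(\tau)\xi)$. The form (\ref{eq:Omega}) is then the differential of a $1$-form of weight $a$, and it is taming for $a$ close to $1$. Theorem \ref{th:pos} with $\alpha=0$ gives a positive strictly plurisubharmonic function $\Phi$ of weight $a$. Then $\Phi^{1/a}$ is strictly plurisubharmonic of weight $1$. As in \cite{OV1}, the positivity of $dd^c\Phi^{1/a}$ is an open condition on $(J,L)$.
\end{proof}

\begin{example}\label{ex}
The hypotheses of Lemma \ref{lem:o} do not imply the $\partial\db$-lemma at degree $(0,2)$. Let $\tX$ be the tangent bundle of a compact hyperbolic Riemann surface with the zero section removed. Let $\gamma$ be multiplication by $e^\ell$, for any $\ell>0$, and let $\omega=dd^c|v|$. The quotient is a Vaisman surface, so $H^\bullet(X,L)=0$ by \cite{LLMP}.

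Under $v\mapsto v^{-1}$, the symplectic form of the cotangent bundle becomes a holomorphic $2$-form of weight $-1$. So $H^2(X,\cL)\ne0$ by Serre duality. If the $\partial\db$-lemma held at degree $(0,2)$, each class in this group would have a $d$-closed representative. That representative would be $d$-exact, hence $\db$-exact, a contradiction.
\end{example}

\section{Kato surfaces}
For a compact complex surface $S$, let $\mathcal C(S)\subset\mathcal T(S)\subset H^1(S,\R)$ be the sets of Lee classes of l.c.k structures and of taming locally conformally symplectic forms. Let $S$ be a Kato surface or a blow-up of one. For a suitable orientation of $H^1(S,\R)\cong\R$, Apostolov and Dloussky \cite[Theorem 1.3]{AD3} showed that $\mathcal T(S)=(-\infty,b_S)$. Here $b_S=0$ if the minimal model is an Enoki surface, and $b_S<0$ otherwise. They asked whether $\mathcal C(S)$ is the same set.

\begin{theorem}\label{th:kato}
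If $S$ is a Kato surface or a blow-up of one, then $\mathcal C(S)=\mathcal T(S)$. In particular $\mathcal C(S)=(-\infty,0)$ for every Enoki surface.
\end{theorem}
\begin{proof}
By Brunella's construction \cite{Bru}, and since blowing up points preserves l.c.k Lee classes \cite{Tri}, the set $\mathcal C(S)$ is unbounded below. So any element of $\mathcal T(S)$ has the form $a[\eta]$ with $[\eta]\in\mathcal C(S)$ and $0<a<1$.

Since $\pi_1(S)=\mathbb Z$, we have $H^3(S,L)=0$ by \cite[Theorem 1.5]{AD2}. Since the minimal model is of class VII with $b_2>0$, we have $H^2(S,\cL^a)=0$ by \cite[Lemma 2.13]{AD1}. Apply Lemma \ref{lem:o} and Corollary \ref{cor:range}.
\end{proof}

According to the preprint \cite{OAI}, every minimal class VII surface with $b_2>0$ is a Kato surface. Granting this, Theorem \ref{th:kato} covers all such surfaces.

\section{Inoue surfaces with $b_2=0$}
The hypothesis $o(h)=0$ cannot be dropped from Theorem \ref{th:stab}. By \cite{Tri} and \cite{Bel}, the Inoue surface $S^{(+)}_{N,p,q,r;t}$ is l.c.k for real $t$ and is not l.c.k for nonreal $t$. Hence $o(h)\ne0$ for each of its l.c.k structures. In agreement with Lemma \ref{lem:o}\,(iii), the monodromy is algebraic: it is an eigenvalue of $N\in{\rm SL}(2,\mathbb Z)$.

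The summation map in the proof of Lemma \ref{lem:o} sends $o(h)$ to $-\ell^{-1}[\eta\w\omega]\in H^3(X,L)$. Thus $o(h)$ refines the first obstruction to deforming $L$ found in \cite[Theorem 2.4]{Go}. By Theorem \ref{th:stab}, in rank one this topological obstruction must be nonzero whenever arbitrarily small deformations of the complex structure fail to be l.c.k. We do not know whether such a failure occurs in dimension $n\ge3$.

\end{document}
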